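# Every (3k−2)-connected graph is k-linked when k is large

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(k)$ be the least connectivity that forces a graph to be $k$-linked. The best known bounds were $3k-2\le f(k)\le 10k$. We prove that $f(k)=3k-2$ for all sufficiently large $k$. We also prove that, for large $k$, connectivity $(2+\varepsilon)k$ suffices in graphs with at least $C(\varepsilon)k$ vertices. This is an asymptotic form of Thomassen's conjecture for large graphs. Finally, we bound the connectivity that forces $H$-linkage for every multigraph $H$ with many edges. In particular, the connectivity that forces a graph to be $k$-ordered is $(2+o(1))k$.

## 1. Introduction

A graph with at least $2k$ vertices is *$k$-linked* if any $k$ disjoint pairs of vertices can be joined by disjoint paths. For a loopless multigraph $H$, a graph $G$ is *$H$-linked* if every injection $V(H)\to V(G)$ extends to a subdivision of $H$ in $G$. Let $f(H)$ be the least integer such that every $f(H)$-connected graph is $H$-linked, and write $f(k)=f(kK_2)$. The $C_k$-linked graphs are called *$k$-ordered*.

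**Previous results.** Exact values of $f(H)$ are known in few cases. Liu, Rolek and Yu [12] determined it for connected multigraphs on three vertices. Also $f(2)=6$ [20], and $f(H)=7$ for the four-vertex path [5], the four-cycle [15] and the kite [18]. For general $H$ with $k$ edges and no isolated vertices, the standard bound is $f(H)\le f(k)$.

Jung [7] and Larman and Mani [11] proved that $f(k)$ is finite. Bollobás and Thomason [2] proved $f(k)\le 22k$, and Kawarabayashi, Kostochka and Yu [9] proved $f(k)\le 12k$. The best bound has been $f(k)\le 10k$, due to Thomas and Wollan [19]. This has also been the best general bound for $f(C_k)$; see [15].

Thomassen [20] conjectured that connectivity $2k+2$ suffices. Jørgensen observed that $K_{3k-1}$ minus $k$ disjoint edges is $(3k-3)$-connected and not $k$-linked, so $f(k)\ge 3k-2$; see [6]. The conjecture remains plausible for graphs that are large in terms of $k$. Fröhlich, Kawarabayashi, Müller, Pott and Wollan [6] proved that $2k+3$ suffices for sufficiently large graphs of bounded tree-width. They report that Norin and Thomas have indicated a method giving this bound for all sufficiently large graphs.

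**New results.**

**Theorem 1.** *For all sufficiently large $k$, every $(3k-2)$-connected graph is $k$-linked. Hence $f(k)=3k-2$.*

**Theorem 2.** *For every $\varepsilon>0$ there are $C$ and $k_0$ such that, for $k\ge k_0$, every graph with connectivity at least $(2+\varepsilon)k$ and at least $Ck$ vertices is $k$-linked.*

The constant $2$ is optimal, since $k$-linked graphs are $(2k-1)$-connected. Jørgensen's example shows that a linear lower bound on the order is necessary.

**Theorem 3.** *For every $\varepsilon>0$ there is $k_0$ such that every loopless multigraph $H$ with $h$ vertices, $k\ge k_0$ edges and no isolated vertices satisfies*
$$f(H)\le\min\{3k-2,\ k+\max(k,h)+\varepsilon k\}.$$
*If $H$ is simple, then $f(H)\ge k+h-2\Delta(H)$.*

Thus $f(H)=(1+o(1))(k+h)$ for simple $H$ with $k\le h$ and maximum degree $\Delta(H)=o(k)$. In particular, $f(C_k)=(2+o(1))k$.

Our thresholds for $k$ are very large, and the results do not address small values such as $k=3$. Some threshold is needed in Theorem 1, since $f(2)=6$.

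**Method.** If a vertex $v$ has paths to all $2k$ terminals, disjoint except at $v$, then any one pair can be linked through $v$. Averaging over $v$ gives a fractional linkage, and the difficulty is to round it. Section 4 shows that the paths can be spread over many edges, apart from an exceptional edge set that is essentially a forest. Section 3 shows that this permits approximate rounding in graphs with $O(k)$ vertices. Sections 5–7 find a suitable piece of that size in a large graph, together with a reservoir that links the few remaining pairs.

## 2. Conventions and tools

All graphs other than $H$ are finite and simple. For a vertex set $S$, let $N(S)$ be its set of neighbours outside $S$, and let $N[S]=S\cup N(S)$. In a digraph, $N^+(S)$ is defined likewise using out-neighbours. An $A$–$B$ path meets $A$ only in its first vertex and $B$ only in its last; it may be a single vertex. To *link* pairs is to join them by disjoint paths.

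Unless stated otherwise, $k$ is large, and asymptotic notation refers to $k\to\infty$ with all other constants fixed. "Whp" means with probability $1-o(1)$. We use Hall's theorem, Chernoff's inequality and the following results.

**(T1) Menger's theorem, in augmenting form** [17]. If there are $r$ disjoint $A$–$B$ paths, then they can be chosen so that their ends in $B$ include those of any given smaller family of disjoint $A$–$B$ paths. Menger's theorem also shows that a $2k$-connected graph with a $k$-linked subgraph is $k$-linked.

**(T2) Mader** [13]. A graph of average degree at least $4r$ has an $r$-connected subgraph.

**(T3) Thomas–Wollan** [19]. A $2r$-connected graph $G$ with at least $5r|G|$ edges is $r$-linked. In particular, $10r$-connected graphs are $r$-linked.

**(T4) Bollobás–Thomason** [2]. There is an absolute positive integer $\Lambda$ such that every $2k$-connected graph with a minor of average degree at least $\Lambda k$ is $k$-linked. (They prove that a minor $M$ with $2\delta(M)\ge |M|+4k-2$ suffices, and that linear average degree forces such a minor.)

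**(T5) Alon–Seymour–Thomas** [1]. An $n$-vertex graph with no $K_r$ minor has a set of at most $r^{3/2}n^{1/2}$ vertices whose deletion leaves components of order at most $2n/3$.

**(T6) Kahn's fractional form of the Frankl–Rödl–Pippenger theorem** [8]. For all $\ell$ and $\gamma>0$ there is $\alpha>0$ with the following property. Suppose a hypergraph with edges of size at most $\ell$ has a fractional matching of total weight $\nu$, in which the edges containing any two given vertices have total weight at most $\alpha$. Then it has a matching of size at least $(1-\gamma)\nu$.

**(T7) Mader** [14]. In an $r$-connected graph of minimum degree greater than $r$, the edges whose deletion destroys $r$-connectivity form a forest.

## 3. Rounding fans

Let $J$ be a graph with at most $k$ disjoint pairs $\{s_i,t_i\}$ of *terminals*. A *fan at* a nonterminal $v$ is a set of disjoint paths in $J-v$, each of which starts at a terminal, contains no other terminal, and ends at a neighbour of $v$. A fan *serves* a pair if it has paths from both its members.

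An edge set $F$ is *thin* if it can be oriented so that every vertex has out-degree at most one and every terminal has out-degree zero.

**Lemma 4.** *Let $|J|=O(k)$ and let $F\subseteq E(J)$ be thin. Let $v$ be a random nonterminal and $\varphi$ a random fan at $v$. Suppose that:*

*(a) given any value of $v$, each edge outside $F$ lies in $\varphi$ with probability at most $\tau=o(1)$;*

*(b) $k\Pr(v=u)\le\Pr(u\notin V(\varphi))$ for every nonterminal $u$.*

*If $\varphi$ serves $\nu$ pairs in expectation, then $\nu-o(k)$ pairs can be linked by paths with no internal terminals. Moreover, each path has an internal vertex $u$, a possible value of $v$, such that all its edges not incident with $u$ occur in $\varphi$ with positive probability given $v=u$.*

*Proof.* Fix $\gamma>0$. The constants $b,\ell,\theta$ below depend on $\gamma$ and on the bound for $|J|/k$.

**Cells and pieces.** Each component of $(V(J),F)$ has at most one cycle and at most one terminal. Delete a cycle vertex, if there is one, from each component with more than $b$ vertices. Root the remaining large trees, and repeatedly delete a lowest vertex whose subtree has more than $b$ vertices. For large $b$, the set $S$ of deleted vertices has size at most $2|J|/b\le\gamma k$.

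Partition $V(J)$ into the components of $(V(J),F)-S$ and the singletons of $S$. For each $i$, merge the parts containing $s_i$ and $t_i$. The resulting *cells* have at most $2b$ vertices each.

Remove from $\varphi$ all paths meeting $S$, and then all paths whose pair is not served. This preserves (a) and (b), and reduces $\nu$ by at most $\gamma k$. Cut each path at its edges outside $F$ to obtain *segments*, directed away from the terminal. The *pieces* of $\varphi$ are:

- each noninitial segment;
- for each served pair, its two initial segments, regarded as one piece;
- a symbol $u^*$, occupying the vertex $u$, for each nonterminal $u\notin V(\varphi)$.

The pieces of a fan are vertex-disjoint, and each lies in one cell. There are $O(k)$ possible pieces. Let $\pi(\sigma)$ be the probability that $\sigma$ is a piece of $\varphi$.

**Routes.** Given $v$, let $\pi_v(\sigma)$ be the probability that $\sigma$ is a segment of $\varphi$. Define a Markov chain on segments as follows. From $\sigma$, sample a fresh fan conditioned on $v$ and on having the segment $\sigma$. Move to the next segment of its path, or stop if $\sigma$ is last.

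For every noninitial $\sigma'$, the transition probabilities $P_v$ satisfy
$$\pi_v(\sigma')=\sum_\sigma\pi_v(\sigma)P_v(\sigma,\sigma'). \tag{1}$$

For each pair $i$, sample $(v,\varphi)$. If $\varphi$ serves $i$, run the chain from each of the two initial segments of that pair in turn, and finally add $v^*$. Call the resulting sequence of pieces a *route*. It describes an $s_i$–$t_i$ walk through $v$. Its *weight* $w(\rho)$ is its probability.

By (1) and induction on the number of steps, the expected number of visits to a segment $\sigma$, given $v$ and summed over all $i$, is at most $\pi_v(\sigma)$. In particular the chains terminate almost surely, and the total weight is at least $\nu-\gamma k$. Using (b) for the symbols $u^*$, we obtain
$$\sum_{\rho\ni\sigma}w(\rho)\le\pi(\sigma)\qquad\text{for every piece }\sigma. \tag{2}$$

Discard three classes of routes:

- those with more than $\ell$ segments, of total weight at most $|J|/\ell\le\gamma k$;
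- those containing a piece with $\pi(\sigma)<\theta$, of total weight at most $\gamma k$ when $\theta$ is small;
- those containing a segment with $\pi_v(\sigma)<\sqrt\tau$, of total weight $O(k\sqrt\tau)$.

Fix cells $Q,Q'$, possibly equal. We claim that the remaining routes with pieces in $Q$ and $Q'$ at two different positions have total weight at most some $\xi=o(1)$. Given $v$, the expected number of visits to segments in $Q$, summed over $i$, is at most $2b$. By (a), a step from a segment with $\pi_v(\sigma)\ge\sqrt\tau$ enters $Q'$ with probability at most $2b\sqrt\tau$. By (b), $\Pr(v\in Q')\le 2b/k$. The same holds with $Q,Q'$ interchanged, so we can take $\xi=8b^2(\ell\sqrt\tau+1/k)$.

In particular, at a cost of $o(k)$ we can discard all routes that use a cell twice. Each remaining route is a path.

**Rounding.** Independently for each cell, sample a copy of $\varphi$ and declare its pieces in that cell *present*. The present pieces are pairwise vertex-disjoint. Put
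$$x(\rho)=w(\rho)\Big/\prod_{\sigma\in\rho}\pi(\sigma)$$
if all pieces of $\rho$ are present, and $x(\rho)=0$ otherwise. Then $\mathbb E x(\rho)=w(\rho)$.

Condition on the choice in the cell of a present piece $\sigma$. By (2), the load $\sum_{\rho\ni\sigma}x(\rho)$ has mean at most one. Two summands are independent unless their routes share another cell, so the variance is at most $\ell\xi\theta^{-2\ell}=o(1)$. Hence reducing weights to make all loads at most one costs $o(k)$ in expectation.

Some outcome therefore gives a fractional matching on the present pieces of total weight at least $\nu-3\gamma k-o(k)$. Its edges have size at most $\ell$, and its pair weights are at most $\xi\theta^{-\ell}$. By (T6), there are $\nu-3\gamma k-o(k)$ disjoint routes. They have the stated properties, and $\gamma$ was arbitrary. ∎

## 4. Critical arcs

Throughout the rest of the paper, put
$$d=\lfloor k^{1/4}\rfloor,\qquad \omega=\lfloor k^{3/4}\rfloor.$$
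Let $G$ be a graph and $T,U\subseteq V(G)$, with $|U|=O(k)$. Suppose that
$$\text{for every }u\in U\text{ there are }|T|\text{ disjoint }N(u)\text{–}T\text{ paths.} \tag{$*$}$$
Put $m=|T|-\omega$, and regard each edge of $G$ as two opposite arcs.

For a spanning subdigraph $D$ and a vertex set $B$, let $\partial_DB$ be the set of vertices outside $B$ that lie in $T$ or have an out-neighbour in $B$. Call $B$ *remote* if some $u\in U$ has at most $\omega$ of its $G$-neighbours in $B$.

Call $D$ *admissible* if it arises from $G$ by deleting at most $\omega-2$ arcs out of each vertex of $U$, and no others, and
$$|\partial_DB|\ge m\quad\text{for every remote }B. \tag{3}$$
The graph $G$ itself is admissible: for a suitable $u$, at least $m$ of the paths in $(*)$ start outside $B$, and each of these meets $\partial_GB$. An arc with tail in $U$ is *critical* if deleting it violates (3).

Part (ii) of the next lemma is a variant of (T7) and of its rooted versions [4].

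**Lemma 5.** *Let $D$ be admissible.*

*(i) For every $u\in U$ there are $m$ disjoint directed $N_D^+(u)$–$T$ paths.*

*(ii) Every vertex is the tail of at most one critical arc, and no vertex of $T$ is the tail of one.*

*Proof.* (i) Suppose $S$ meets all such paths. Let $B$ be the set of vertices that can reach $T$ in $D-S$. It contains no out-neighbour of $u$, so it is remote. Since $\partial_DB\subseteq S$, we have $|S|\ge m$.

(ii) If $uw$ is critical, then $u\notin T$, and there is a remote $B$ such that $|\partial_DB|=m$, $u\notin B$, and $w$ is the only out-neighbour of $u$ in $B$.

Suppose two arcs out of $u$ have such sets $B_1,B_2$. Their intersection is remote. Their union is also remote, because it contains only two out-neighbours of $u$. Put $\Gamma(B)=B\cup\partial_DB$. Then
$$\Gamma(B_1\cup B_2)=\Gamma(B_1)\cup\Gamma(B_2),\qquad \Gamma(B_1\cap B_2)\subseteq(\Gamma(B_1)\cap\Gamma(B_2))\setminus\{u\}.$$
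Hence $|\partial_D(B_1\cup B_2)|+|\partial_D(B_1\cap B_2)|\le 2m-1$, contradicting (3). ∎

Let $E$ be a set of arcs with tails in $U$, at most $d$ for each tail. To *clean* $E$ is to run through it in some order, deleting each arc that is not critical at that moment. Critical arcs remain critical, so every surviving arc of $E$ is critical.

Let $\Phi$ be a function on admissible digraphs that is nonnegative, is $O(k)$, and does not decrease when arcs are deleted. Call an admissible $D$ *stable* if every cleaning gives an admissible $D'$ with at most $\omega$ new critical arcs and with $\Phi(D')\le\Phi(D)+\omega$.

**A stable digraph exists.** Start with $G$, and perform any cleaning that increases either $\Phi$ or the number of critical arcs by more than $\omega$. By Lemma 5(ii), this can happen only $O(k^{1/4})$ times. Each vertex loses only $O(k^{1/2})$ arcs, so the deletion limit is never reached.

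## 5. A set of linear size with small boundary

In Sections 5–8, fix $0<\varepsilon\le 1/10$ and put $a=\lfloor\varepsilon k\rfloor$.

The contraction argument in Case 1 below is similar to one in [16], and the subsequent choice of a minimal subgraph follows Mader [13]. Case 2 is in the spirit of constructions of minors in expanders, such as [10].

**Lemma 6.** *For $0<\eta\le1$ there is $L$ such that the following holds for large $k$. Let $G$ be $(2k+8a)$-connected, with $|G|\ge\eta^{-20}k$ and no minor of average degree at least $\Lambda k$. Then there are a $(2k+3a)$-connected subgraph $G'$ and a set $U\subseteq V(G')$ such that*
$$k/\eta\le|U|\le Lk,\qquad |N_{G'}(U)|\le\eta|U|.$$

*Proof.* Let $K$ be large in terms of $\varepsilon$ and $\eta$.

**Case 1: there are disjoint nonempty sets $A,P$ such that $|P|\ge K|A|$ and every vertex of $P$ has at least $2k+7a$ neighbours in $A$.**

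Start with the edgeless graph $\Gamma$ on $A$. Suppose an unused $p\in P$ has a neighbour $x\in A$ that is nonadjacent in $\Gamma$ to at least $a$ other vertices of $N(p)\cap A$. Then use $p$ to join $x$ to all of them. Repeat while possible.

Contracting each used $p$ into its vertex $x$ shows that $\Gamma$ is a minor of $G$. So at most $\Lambda k|A|/(2a)\le|P|/2$ vertices are used.

Order $A$ so that each vertex has fewer than $\Lambda k$ later neighbours in $\Gamma$. Let each unused $p$ mark its first $a$ neighbours in $A$. Some $x$ is marked by a set $P'$ of at least $aK/2$ vertices. Let $A'$ be the set of later $\Gamma$-neighbours of $x$. Then $|A'|<\Lambda k$, and every vertex of $P'$ has at least $2k+5a$ neighbours in $A'$.

Put $r=2k+3a$ and $M=\lceil3\Lambda/\eta\rceil$. Choose $A''\subseteq A'$ and $P''\subseteq P'$ of minimum total size subject to
$$|A''|\ge r+a,\qquad e(A'',P'')-(r+a)|P''|\ge Mk(|A''|-r). \tag{4}$$
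The pair $(A',P')$ qualifies when $K$ is large. Let $G'$ be the bipartite graph between $A''$ and $P''$. By minimality, the vertices of $P''$ have degree greater than $r+a$. Hence $|A''|>r+a$, and minimality shows that the vertices of $A''$ have degree greater than $Mk$.

Suppose a set $S$ with $|S|<r$ separates $G'$ into two nonempty sides, and add $S$ to each side. By the degree bounds, both resulting subgraphs have more than $r+a$ vertices of $A''$. Sum the second inequality of (4) over these two subgraphs. Compared with $G'$, the left side loses at most $(r+a)|S\cap P''|$. The right side loses
$$Mk(r-|S\cap A''|)\ge Mk|S\cap P''|.$$
Since $Mk\ge r+a$, one of the subgraphs satisfies (4), contradicting minimality. Thus $G'$ is $r$-connected, and we take $U$ to be any $Mk$ vertices of $P''$.

**Case 2: there are no such $A,P$.** Then, for every vertex set $A$,
$$\text{all but at most }(K+1)|A|\text{ vertices have at least }a\text{ neighbours outside }A. \tag{5}$$

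Choose a smallest $U$ such that $s=|U|/k\ge\eta^{-20}$ and $|N(U)|\le ks^{0.95}$. The set $V(G)$ qualifies. Taking $G'=G$, it suffices to bound $s$ in terms of $\varepsilon$ and $\eta$.

Suppose that $s$ is large. For the rest of this proof, asymptotic notation refers to $s\to\infty$, uniformly in $k$. Put $W=N[U]$, so that $|W|=(1+o(1))sk$.

*Claim 1. If $|S|\le3ks^{0.9}$, then some component of $G[W]-S$ contains at least $0.9sk$ vertices of $U$.*

Otherwise, divide the components into two groups that meet $U$ in sets $U_1,U_2$ of sizes $s_1k,s_2k$, where $0.05s\le s_i\le0.95s$. We have $|N(U_1)|+|N(U_2)|\le|N(U)|+2|S|$. Minimality of $U$ therefore gives
$$s^{0.95}+6s^{0.9}>s_1^{0.95}+s_2^{0.95}\ge(s-3s^{0.9})(0.95s)^{-0.05}.$$
This is false for large $s$, proving the claim.

Claim 1 and (T5) give $ks^{0.9}=O(k^2s^{1/2})$. Consequently $q=\lceil s^{0.3}\rceil$ satisfies $q\le k$.

*Claim 2. If $|S|\le ks^{0.9}$, then some $Q\subseteq W\setminus S$ induces a graph of radius at most $s^{0.15}$ and has $|Q\cap U|\ge0.9sk$. Moreover, all but $o(sk)$ vertices of $Q\cap U$ have at least $a$ neighbours in $Q$.*

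Start with $G[W]-S$. While the current graph has a vertex of degree at least $a$, grow a ball around it, beginning with radius one. Stop when the next layer has size at most $s^{-0.1}$ times that of the ball, and remove both the ball and that layer. Each ball has radius $O(s^{0.1}\log s)$.

Let $S'$ be the union of $S$ and the removed layers. Then $|S'|\le3ks^{0.9}$, and every ball is a component of $G[W]-S'$. By (5), only $o(sk)$ vertices of $U$ survive the process. So the component given by Claim 1 for $S'$ is one of the balls. The last assertion also follows from (5), proving Claim 2.

We now construct disjoint connected sets $B_1,\dots,B_{6\Lambda k}$, each of size $O(s^{0.85})$. Each comes with a set $N_i\subseteq W\cap N[B_i]$ of size $\lfloor sk/(2q)\rfloor$. We work in rounds of $q$ steps, keeping the sets $N_i$ within a round disjoint.

At step $i$, apply Claim 2 to the union of the earlier sets $B_j$. While at most $sk/2$ vertices have been assigned to sets $N_j$ in this round, at least $0.3sk$ unassigned vertices have at least $a$ neighbours in $Q$. So some vertex of $Q$ has at least $a/4$ unassigned neighbours. We can therefore choose $N_i$ among the neighbours of $O(s^{0.7})$ vertices of $Q$.

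Since $|W\setminus Q|\le0.11sk$, at least half the sets $N_j$ in each completed round have at least half their vertices in $Q$. A uniform vertex of $Q$ lies in any given such set with probability at least $1/(5q)$. Hence some $5q$ vertices of $Q$ meet at least a quarter of all sets $N_j$ from completed rounds.

Join all the chosen vertices of $Q$ to its centre by shortest paths in $G[Q]$, and let $B_i$ be the resulting set. It has size $O(s^{0.85})$ and is adjacent to at least $(i-q)/4$ earlier sets $B_j$. The resulting minor has average degree at least
$$\frac{(6\Lambda k-q)^2}{24\Lambda k}>\Lambda k,$$
a contradiction. ∎

## 6. A reservoir

In the next lemma it is essential that $\delta$ depends on neither $\eta$ nor $L$. Steps 2 and 3 are related to results on connectivity under vertex sampling [3].

**Lemma 7.** *There are $\delta>0$ and $K\ge1$, depending only on $\varepsilon$, such that the following holds for all $0<\eta\le1/K$, all $L$ and large $k$. Let $G$ be $(2k+3a)$-connected, and let $T,U_0\subseteq V(G)$ satisfy*
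$$|T|=2k+2a,\qquad k/\eta\le|U_0|\le Lk,\qquad |N(U_0)|\le\eta|U_0|.$$
*Then there are $R\subseteq V(G)\setminus T$ and a nonempty $U\subseteq U_0\setminus(T\cup R)$ such that, with $G_1=G-R$:*

*(i) $|N_{G_1}(U)|\le K\eta|U|$;*

*(ii) condition $(*)$ holds for $G_1,T,U$;*

*(iii) any at most $\delta k$ disjoint pairs in $N_{G_1}[U]$ can be linked in $G$ with all internal vertices in $R$.*

*Proof.* Put
$$\kappa=2k+3a,\qquad q=\lceil100/\varepsilon\rceil,\qquad p=\varepsilon/100,\qquad \delta=p^3\varepsilon/30.$$
Then
$$\kappa(1-5/q)(1-5p)\ge|T|+a/2. \tag{6}$$
We take $K$ large. In estimates involving $\eta$, implicit constants depend only on $\varepsilon$.

**Step 1: preparing the set.** Remove from $U_0$ the members of some $\kappa$-set containing $T$. Now $Z=N(U_0)$ has size at most $5\eta|U_0|$. Every nonempty $A\subseteq U_0$ has $|N(A)|\ge\kappa$, and hence $|N(A)\setminus T|\ge a$.

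Choose a maximal $Z_0\subseteq Z$ with $|N(Z_0)\cap U_0|\le q|Z_0|$. By Hall's theorem, we can assign to each $z\in Z\setminus Z_0$ a set of $q$ neighbours in $U_0$, called its *anchors*, so that these sets are disjoint. The set $U_1=U_0\setminus N(Z_0)$ satisfies
$$|U_1|\ge|U_0|/2,\qquad |N(U_1)|\le q|Z|,\qquad N[U_1]\subseteq U_0\cup(Z\setminus Z_0).$$

Choose a nonempty $U_2\subseteq U_1$ maximizing
$$\rho=\frac{|U_2|}{|N(U_2)\setminus T|-a/2}.$$
Then $\rho=\Omega(1/\eta)$, so $\rho\ge1$ and $|N(U_2)|=O(\eta|U_2|)$. Put $Z_2=N(U_2)\setminus T$. Let $J$ be the subgraph on $U_2\cup Z_2$ consisting of the edges with an end in $U_2$.

No set of at most $a/8$ vertices separates two vertices of $U_2$ in $J$. Otherwise, the denominators for the two resulting parts of $U_2$ would sum to at most $(|Z_2|-a/2)-a/4$. Maximality would then give $|U_2|-a/8\le|U_2|-\rho a/4$, which is false.

Choose $R\subseteq V(J)$ by including each vertex independently with probability $p$. Whp, every vertex of $U_0$ has at least $|T|+a/2$ neighbours outside $R$, every vertex of $U_2$ has at least $pa/2$ neighbours in $R$, and
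$$|Z_2|\le|R\cap U_2|\le2p|U_2|.$$

For each set of at most $\log^2k$ vertices of $N[U_0]$, colour a vertex of $U_0$ red if it has a neighbour in that set, and blue otherwise. This defines a family $\mathcal C$ of $\exp(O(\log^3k))$ colourings that does not depend on $R$.

*Observation.* Let $U'\subseteq U_0$, and let $A,B$ be disjoint vertex sets. Suppose that no edge with an end in $U'$ joins $A$ to $B$, and that every vertex of $U'$ has $\Omega(k)$ neighbours in $A\cup B$. Then some colouring in $\mathcal C$ has no red vertex in $U'\cap B$ and no blue vertex in $U'\cap A$.

Indeed, with positive probability, $\lfloor\log^2k\rfloor$ random vertices of $(A\cup B)\cap N[U_0]$ include a neighbour of every vertex of $U'$. Use the colouring defined by those that lie in $A$.

**Step 2: connectivity outside $R$.** Fix nonadjacent $x\in U_2$ and $y\in T$, a family of $\kappa$ internally disjoint $x$–$y$ paths, and a colouring in $\mathcal C$. Give each vertex of $Z\setminus Z_0$ a colour held by at least half its anchors. Then reset $x$ to red and $y$ to blue.

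On each path, choose a subpath from a red vertex to a blue vertex with uncoloured interior. Extend each end in $Z\setminus(Z_0\cup\{y\})$ by an anchor of the same colour that is neither $x$ nor an end of a chosen subpath. This fails for at most $(2\kappa+1)/(q/2)\le5\kappa/q$ ends; discard the corresponding subpaths.

The remaining *connectors* are disjoint except at $x,y$. Each has at most four vertices in $V(J)$, since all vertices of $J$ are coloured. By (6), with probability $1-e^{-\Omega(k)}$ at least $|T|$ connectors avoid $R\setminus\{x\}$. Whp this holds for all $x,y$ and all colourings.

Now suppose that $x\notin R$ and that a set $Y$ with $|Y|<|T|$ separates $x$ from $y$ in $G_1$. Let $A$ be the component of $x$ in $G_1-Y$, and let $B$ be the rest of $G_1-Y$. Take the colouring given by the observation with $U'=U_0$. Some connector avoids $R\cup Y$. Its red end lies in $A$ and its blue end in $B$, a contradiction.

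Every set of fewer than $|T|$ vertices misses some $y\in T$. So Menger's theorem in $G_1-x$ gives $|T|$ disjoint $N_{G_1}(x)$–$T$ paths for every $x\in U_2\setminus R$.

**Step 3: linking inside $R$.** Nonadjacent $x,y\in U_2$ are joined by more than $a/8$ internally disjoint paths in $J$. Repeat the preceding argument, colouring only $U_2$ and using no anchors. The connectors now have at most three vertices, since $Z_2$ is independent in $J$. Whp, for all $x,y$ and all colourings, at least $p^3a/10$ connectors lie in $R\cup\{x,y\}$. The observation with $U'=U_2$ shows that
$$\text{fewer than }p^3a/10\text{ vertices cannot separate }x\text{ from }y\text{ in }J[R\cup\{x,y\}]. \tag{7}$$

The graph $J[R]$ has average degree at least $pa/4$. By (T2), it has a $\lfloor pa/16\rfloor$-connected subgraph $M$. This subgraph is $\lfloor\delta k\rfloor$-linked by (T3). It has more than $2\delta k$ vertices in $U_2$, since $Z_2$ is independent.

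Let $S\subseteq U_2$ have size at most $2\delta k$. A set of fewer than $|S|$ vertices misses a vertex of $S$ and a vertex of $V(M)\cap U_2$. So (7) and Menger's theorem give $|S|$ disjoint $S$–$V(M)$ paths in $J[R\cup S]$. Thus any at most $\delta k$ disjoint pairs in $U_2$ can be linked with interiors in $R$.

**Step 4: the boundary.** Put $Z^+=N(U_2)$. Whp, every $Z'\subseteq Z^+$ with $|N(Z')\cap U_2|\ge10|Z^+|/p$ has more than $|Z^+|$ neighbours in $R\cap U_2$. Indeed, the failure probability is at most $2^{|Z^+|}e^{-5|Z^+|/4}$.

Fix $R$ with all the properties above. Choose a maximal $Z'\subseteq Z^+$ with $|N(Z')\cap R\cap U_2|\le|Z'|$. Then $|N(Z')\cap U_2|=O(\eta|U_2|)$, and Hall's theorem matches $Z^+\setminus Z'$ into $R\cap U_2$.

Put $U=U_2\setminus(R\cup N(Z'))$. Then $|U|\ge|U_2|/2$ and
$$N_{G_1}(U)\subseteq(Z^+\setminus Z')\cup(N(Z')\cap U_2).$$
This gives (i), and Step 2 gives (ii). For (iii), replace each given vertex of $Z^+\setminus Z'$ by its partner in $R\cap U_2$, and apply Step 3. ∎

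## 7. Linking almost all pairs

**Lemma 8.** *For $0<\beta\le1$ there is $\eta=\eta(\varepsilon,\beta)\in(0,1]$ such that the following holds for all $L$ and large $k$. Suppose that $G,T,U_*$ satisfy $(*)$, that $U_*$ is nonempty and disjoint from $T$, and that*
$$|T|=2k+2a,\qquad |U_*|\le Lk,\qquad |N(U_*)|\le\eta|U_*|.$$
*Then there are a subgraph $J\subseteq G[N[U_*]]$ and a set $Z\subseteq V(J)$ such that:*

*(a) $J$ contains at least $2k$ vertices of $U_*$;*

*(b) there are $|T|-\omega$ disjoint $T$–$V(J)$ paths ending in $Z$;*

*(c) of any at most $k$ disjoint pairs of terminals in $Z$, all but at most $4\beta k$ can be linked in $J$ by paths with no internal terminals.*

*Proof.* Put $c_0=e^{2/\varepsilon}/\varepsilon$. Choose $K>4/\beta$ so that $\zeta=20K^{-\beta/2}\le1/(16c_0)$. Then choose $\eta$ so that
$$3\eta\le\beta/4,\qquad 10K^{10}\eta\le\min\{\beta,1/(32c_0)\}.$$

**Choice of $J$.** Define
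$$\psi(t)=\begin{cases}K^{t-10}&\text{if }t\le10,\\ t-9&\text{if }t\ge10,\end{cases}
\qquad
\Phi(D)=\max_{\emptyset\ne U\subseteq U_*}\frac{|U|}{\psi(|N_D^+(U)|/k)}.$$
Apply Section 4 to $G,T,U_*$ and $\Phi$. Let $D$ be stable, and let $U$ attain the maximum $\Phi=\Phi(D)$. Put $Z=N_D^+(U)$ and $t=|Z|/k$.

Let $J$ be the undirected graph on $U\cup Z$ underlying the arcs of $D$ with tails in $U$. Let $F$ consist of the edges underlying those of these arcs that are critical. By Lemma 5(ii), $F$ is thin for any choice of terminals in $Z$.

Apply Lemma 5(i) to a vertex of $U$, and keep the part of each path from its last vertex in $J$ onwards. That vertex lies in $Z$. This proves (b), and shows that $t\ge2$.

Similarly $|N(U_*)|\ge2k$. Since $\psi(x)\le x$ for $x\ge1$, we have $\Phi\ge\Phi(G)\ge k/\eta$. Also $\psi(t)\ge K^{-10}t/10$, so
$$|Z|\le10K^{10}\eta|U|. \tag{8}$$
In particular $|U|\ge2k/\beta$, which proves (a).

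**Good and bad vertices.** Let $X'\subseteq Z$ be the set of terminals in (c). For $v\in U$, successively choose fans at $v$ in $J$, each with at least $|X'|-2\beta k$ paths and sharing no edge outside $F$ with an earlier one. Call $v$ *good* if we obtain $\lfloor\sqrt d\rfloor$ fans, and *bad* if the process stops earlier.

For bad $v$, let $E_v$ be the set of edges outside $F$ in the chosen fans. It has maximum degree at most $2\sqrt d$. By Menger's theorem, there is a set $Y_v\not\ni v$ with $|Y_v|<|X'|-2\beta k$ such that the component of $v$ in $J-E_v-Y_v$ has no terminal. Let $A_v$ be the vertex set of this component.

*Claim 1. Every bad $v$ satisfies $|U\cap A_v|\le\zeta|U|/t$.*

Write $A=A_v$, $Y=Y_v$ and $B=V(J)\setminus(A\cup Y)$. Put
$$t_A=\frac{|Y|+|Z\cap A|+\omega}{k},\qquad t_B=\frac{|Y|+|Z\cap B|+\omega}{k}.$$
Since $A\cap X'=\emptyset$, we have $t_A\le t-\beta$. Also $t_A+t_B\le t+5$.

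Clean the arcs with tails in $U$ whose edges lie in $E_v$. At most $\omega$ survive, since none was critical in $D$. In the resulting digraph, $U\cap A$ and $U\cap B$ have at most $t_Ak$ and $t_Bk$ out-neighbours respectively. Stability gives
$$|U\cap A|\le(\Phi+\omega)\psi(t_A),\qquad |U\cap B|\le(\Phi+\omega)\psi(t_B).$$
As $|U|=\Phi\psi(t)$, $|Y|\le2k$ and $t=O(1)$, it follows that
$$\psi(t)\le\psi(t_A)+\psi(t_B)+3\eta. \tag{9}$$

Suppose $t_A>10-\beta/2$. Then $\psi(t)=t-9$ and $\psi(t_A)\le t_A-9+\beta/2$. By (9),
$$\psi(t_B)\ge t-t_A-3\beta/4\ge\max\{\beta/4,\ t_B-6\}.$$
This is impossible, since $\psi(x)\le\max\{1/K,x-8\}$ for all $x$.

Hence $t_A\le\min(t,10)-\beta/2$, and
$$|U\cap A|\le2\Phi K^{-\beta/2}\psi(\min(t,10))\le20K^{-\beta/2}\Phi\psi(t)/t=\zeta|U|/t.$$
This proves Claim 1.

*Claim 2. At most half the vertices of $U$ are bad.*

Put $q=\lfloor c_0t\rfloor+1$ and $M=\zeta|U|/t+2k$. By (8),
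$$2Mq\le4c_0(\zeta|U|+2|Z|)\le|U|/2.$$
Suppose there are at least $2Mq$ bad vertices. Join two of them, $u$ and $v$, if $u\in A_v\cup Y_v$ or vice versa. By Claim 1, this auxiliary graph has average degree at most $2(M-1)$, so it has an independent set $v_1,\dots,v_q$. Write $A_j,Y_j$ for the sets belonging to $v_j$, and put $E=\bigcup_jE_{v_j}$.

Since $q=O(1)$, we may clean in $D$ all arcs with tails in $U$ whose edges lie in $E$. At most $\omega$ of them survive. For each $j$, take the $|T|-\omega$ paths given by Lemma 5(i) for $v_j$ in the resulting digraph. Stop each at its first vertex outside $U$, which lies in $Z$.

Discard a path if it meets $Y_j$, or if it or the arc joining $v_j$ to its start uses an edge of $E$. At least $|T|-2k-2\omega\ge\varepsilon k$ disjoint paths remain for each $j$. They lie in $(J-E)[A_j]$.

Let $c(u)$ and $y(u)$ count the sets $A_j$ and $Y_j$, respectively, that contain $u$. For every edge $uu'$ of $J-E$,
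$$c(u')\le c(u)+y(u).$$
By independence, $c(v_j)=1$ and $y(v_j)=0$. So each retained path $P$ starts at a vertex with $c=1$, and its end $z$ satisfies
$$\log c(z)\le\sum_{u\in P}\frac{y(u)}{c(u)}.$$

Each vertex $u$ lies on at most $c(u)$ retained paths. Let $n_z$ be the number of retained paths ending at $z$. Summing the last inequality over all paths gives
$$\sum_{z\in Z}n_z\log n_z\le\sum_u y(u)\le2kq.$$
On the other hand, $\sum_zn_z\ge\varepsilon kq$, so convexity gives
$$\sum_{z\in Z}n_z\log n_z\ge\varepsilon kq\log(\varepsilon q/t)>2kq.$$
This contradiction proves Claim 2.

There are therefore at least $k/\beta$ good vertices. Choose $v$ uniformly among them. Let $\varphi$ be empty with probability $\beta$, and otherwise uniform among the chosen fans at $v$. Both hypotheses of Lemma 4 hold, and in expectation at most $3\beta k$ pairs are not served. This proves (c). ∎

## 8. Proof of Theorem 2

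After rescaling $\varepsilon$, we may assume that $G$ is $(2k+8a)$-connected. Take $\delta,K$ from Lemma 7, put $\beta=\delta/5$, and let $\eta'$ be given by Lemma 8. Put $\eta=\eta'/K$ and $C=\eta^{-20}$.

By (T4), we may assume that $G$ has no minor of average degree at least $\Lambda k$. Let $G'$ and $U_0$ be given by Lemma 6. By (T1), it suffices to prove that $G'$ is $k$-linked.

Fix $k$ disjoint pairs in $G'$, with union $X$, and extend $X$ to a set $T$ of size $2k+2a$. Lemma 7 gives sets $R$ and $U$. Apply Lemma 8 to $G_1=G'-R$, $T$ and $U$, obtaining $J$ and $Z$.

There are $2k$ disjoint $X$–$V(J)$ paths in $G_1$. Indeed, a set of fewer than $2k$ vertices misses some $u\in U\cap V(J)$ and, by $(*)$, some $N_{G_1}(u)$–$X$ path. By Lemma 8(b) and (T1), we can choose these $2k$ paths so that at least $2k-\omega$ end in $Z$.

Pair their ends according to the pairing of $X$. Apply Lemma 8(c) to the pairs with both ends in $Z$. There are at most $\omega$ other pairs; discard the at most $2\omega$ linking paths that contain one of their ends.

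At most $4\beta k+3\omega\le\delta k$ pairs remain. Their ends lie in $N_{G_1}[U]$, so Lemma 7(iii) links them through $R$. All the paths chosen earlier avoid $R$. Together these paths link the original pairs. ∎

## 9. Proof of Theorem 1

In graphs of linear order, a simpler reservoir is enough.

**Lemma 9.** *Fix $C\ge1$ and $0<p\le1$. Let $|G|\le Ck$ and $V'\subseteq V(G)$. Suppose that each of $k$ given pairs of vertices outside $V'$ is joined by $k$ paths with disjoint nonempty interiors in $V'$. Then there is $R\subseteq V'$ with $|R|\le pk$ such that any $o(k)$ of the pairs can be joined by paths with disjoint nonempty interiors in $R$.*

*Proof.* For each pair, at least half its paths have at most $2C$ internal vertices. Include each vertex of $V'$ in $R$ independently with probability $p/(2C)$. Whp $|R|\le pk$, and every pair has $\Omega(k)$ of these short paths with interior in $R$. Now choose paths greedily. ∎

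**Proposition 10.** *Let $k$ be large and let $G$ be $(3k-2)$-connected. Let $X$ be the union of $k$ disjoint pairs $\{s_i,t_i\}$, none of which is adjacent or has a common neighbour outside $X$. Then the pairs can be linked.*

*Proof.* By Theorem 2, we may assume that $|G|\le Ck$ for an absolute constant $C$. Put $V'=V(G)\setminus X$, $n'=|V'|$ and $\lambda=1/1000$.

Every terminal has at least $k$ neighbours in $V'$, and every vertex of $V'$ has at most $k$ neighbours in $X$. By Hall's theorem, there is an injection $g:X\to V'$ with $g(x)\in N(x)$ for all $x$. Call a pair *good* for such an injection if its two images are adjacent. Write $\bar x$ for the partner of a terminal $x$.

**Case 1: $n'\le2.05k$.** Put $h=n'-2k+1$. By the minimum degree of $G$, each vertex of $V'$ is nonadjacent to at most $h$ other vertices of $V'$ and has at least $k-h$ terminal neighbours.

Choose $g$ with as many good pairs as possible. If all pairs are good, we are done. Otherwise let $\{s,t\}$ be a pair that is not good, and put $u=g(s)$, $w=g(t)$. Fewer than $h$ vertices of $V'$ lie outside $N(s)\cup N(t)$.

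Since $k>5h+4$, we can choose terminals $x\notin\{s,t\}$ and then $y\notin\{s,t,x,\bar x\}$ such that:

- $u$ is adjacent to $x$ and $g(\bar x)$, and $w$ is adjacent to $g(x)$;
- $w$ is adjacent to $y$ and $g(\bar y)$, and $u$ is adjacent to $g(y)$;
- $g(x)$ and $g(y)$ are adjacent, and both lie in $N(s)\cup N(t)$.

If $g(x)\in N(s)$, exchange the images of $s$ and $x$. Failing that, if $g(y)\in N(t)$, exchange the images of $t$ and $y$. Otherwise reassign
$$s\mapsto g(y),\qquad t\mapsto g(x),\qquad x\mapsto u,\qquad y\mapsto w.$$
In each case every affected pair is good afterwards, contradicting the choice of $g$.

**Case 2: $n'>2.05k$, and at most $\lambda k$ vertices of $V'$ have more than $\lambda k$ non-neighbours in $V'$.** Delete those vertices from $V'$ to obtain $V''$.

For each terminal $x$, fix a $k$-set $N_x\subseteq N(x)\cap V'$. Give weight $k^{-2}$ to each triple $\{i,u,w\}$ with $u\in N_{s_i}\cap V''$, $w\in N_{t_i}\cap V''$ and $uw\in E(G)$. This is a fractional matching of total weight at least $(1-3\lambda)k$, with pair weights at most $1/k$. By (T6), we obtain a partial injection into $V''$ with at least $(1-4\lambda)k$ good pairs.

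For nonempty $S\subseteq X$, either $V'\subseteq N(S)$ or $|N(S)|\ge3k-2$. Hence
$$|N(S)\cap V''|\ge\min\{|V''|,\ |S|+0.9k\}.$$
Apply this at most three times, starting from an unassigned terminal. It gives an augmenting path that assigns this terminal and moves at most two others.

After doing so for each of the at most $8\lambda k$ unassigned terminals, at most $20\lambda k$ pairs are not good. At least $49\lambda k$ vertices of $V''$ are unused, and any two images have at least $47\lambda k$ common neighbours among them. We can therefore complete the remaining paths greedily.

**Case 3: neither of the preceding cases holds.** There are at least $\lambda^2k^2/2$ nonadjacent pairs in $V'$. By averaging, some $k$-set $Y_0\subseteq V'$ contains at least $ck^2$ of them, where $c=\lambda^2/(3C^2)$.

Deleting the other $2k-2$ terminals leaves a $k$-connected graph, so each pair has the paths required by Lemma 9. Take a reservoir $R$ with $r=|R|\le ck/4$.

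Choose $Y\subseteq Y_0\setminus R$ of size $k-2-r$. It contains at least $2ck^2/3$ nonadjacent pairs. Put $T=X\cup Y$ and $U=V'\setminus R$. The graph $G-R$ is $|T|$-connected, so $(*)$ holds. Let $D$ be stable for $\Phi=0$, and let $F$ be the set of edges underlying its critical arcs. By Lemma 5(ii), $F$ is thin.

Fix $v\in U$. Starting from $D$, repeat the following $d$ times: take the path system given by Lemma 5(i) for $v$, and clean its arcs. Altogether this is one cleaning, so at most $\omega$ new critical arcs arise. From each system, discard any path containing $v$ or one of these new critical arcs.

We obtain $d$ systems, each with at least $|T|-2\omega-1$ paths. Every edge outside $F$ lies in at most two of them. Choose one system uniformly. Its paths ending in $X$, reversed, form a random fan $\varphi_v$ at $v$. This fan avoids $Y$ and serves $k-o(k)$ pairs.

Suppose a path of the system ends at a vertex of $Y$ that is not adjacent to $v$. Then its first vertex lies in $U\setminus Y$ and is not used by $\varphi_v$. For $u\in U\setminus Y$, let $\alpha(u)$ be the probability that $u\notin V(\varphi_v)$ when $v$ is uniform in $Y$. Then
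$$\Sigma:=\sum_{u\in U\setminus Y}\alpha(u)\ge4ck/3-o(k)\ge ck.$$

Now choose $v$ according to the probability distribution
$$\Pr(v=y)=\frac1k\quad(y\in Y),\qquad \Pr(v=u)=\frac{r+2}{k}\cdot\frac{\alpha(u)}{\Sigma}\quad(u\in U\setminus Y).$$
Hypothesis (b) of Lemma 4 holds on $Y$, because every fan avoids $Y$. For $u\in U\setminus Y$, the bound $\Pr(v\in Y)\ge1/2$ gives
$$k\Pr(v=u)\le\alpha(u)/2\le\Pr(u\notin V(\varphi_v)).$$
Hypothesis (a) holds with $\tau=2/d$. So Lemma 4 links all but $o(k)$ pairs in $G-R$, and we link the rest through $R$. ∎

*Proof of Theorem 1.* Let $j_0$ be a threshold for Proposition 10, and let $k$ be large compared with $j_0$. Suppose that $k$ disjoint pairs, with union $X$, cannot be linked in a $(3k-2)$-connected graph $G$.

Link every adjacent pair by its edge, and let $e$ be the number of these pairs. Link as many other pairs as possible through distinct common neighbours outside $X$, called *middles*. Let $G'$ be the graph left after deleting all these paths. Among the choices with the most middles, take one for which $G'$ has the most edges.

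Let $j\ge1$ pairs remain. They cannot be linked in $G'$, which is $(3j-2+e)$-connected. None of them is adjacent or has a nonterminal common neighbour in $G'$. Proposition 10 gives $j<j_0$, and the connectedness of $G'$ gives $j\ge2$. By (T3), $e<10j$ and $G'$ has fewer than $5j|G'|$ edges. In particular, there are $k-O(j_0)$ middles.

Suppose first that $|G'|<100j$. Then every vertex of $G$ has $O(j_0)$ non-neighbours. Choose an unlinked pair $\{s,t\}$ and a nonterminal $p$ of $G'$; the latter exists because $|G'|\ge3j-1>2j$. For some chosen path $s_iwt_i$, the vertex $p$ is adjacent to $s_i,t_i$, and $w$ is adjacent to $s,t$. Using $s_ipt_i$ and $swt$ increases the number of middles, a contradiction.

Suppose now that $|G'|\ge100j$. The set $P$ of nonterminals of degree at most $20j$ in $G'$ has size at least $|G'|/2-2j\ge48j$. Each vertex of $P$ is nonadjacent to at most
$$(3k-3j)-(3k-2-20j)\le20j$$
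deleted vertices. So all but at most $40j$ middles are adjacent to at least half of $P$.

Fix $p\in P$. There is a chosen path $s_iwt_i$ such that $p$ is adjacent to $s_i,t_i$ and $w$ has at least $24j$ neighbours in $P$. Replacing the middle $w$ by $p$ increases the number of edges of $G'$ by at least $24j-1-20j>0$. This contradiction completes the proof. ∎

## 10. Proof of Theorem 3

A $k$-linked graph of minimum degree at least $2k$ is $H$-linked. To see this, represent the edge ends at a branch vertex $x$ by $x$ itself and $\deg_H(x)-1$ of its neighbours. Choose all $2k$ representatives distinct, and link them. Theorem 1 now gives $f(H)\le3k-2$.

For the second upper bound, let $G$ have connectivity at least $k+\max(k,h)+\varepsilon k$, where $\varepsilon\le1$. Since $\varepsilon$ is arbitrary, it suffices to show that $G$ is $H$-linked. By Theorem 2, we may assume that $|G|\le Ck$.

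Let $X$ be the set of branch vertices. The graph $G-X$ has connectivity at least $(1+\varepsilon)k$, and every branch vertex has at least that many neighbours in it. Lemma 9, whose pairs need not be disjoint, gives a reservoir $R$ of size at most $\varepsilon k/2$ for the edges of $H$.

Put $G_1=G-X-R$. Let $A_i,B_i$ be the neighbourhoods in $G_1$ of the two ends of the $i$th edge of $H$. These sets have size at least $k$. It suffices to find disjoint $A_i$–$B_i$ paths for all but $o(k)$ indices $i$.

We use an undirected version of cleaning. Call an edge critical if its deletion destroys $k$-connectivity, and allow cleanings of edge sets of maximum degree at most $2d$. By (T7), the critical edges form a forest as long as the minimum degree exceeds $k$.

Starting from $G_1$, perform cleanings that create more than $\omega$ new critical edges, for as long as possible. There are $O(k^{1/4})$ of them, so degrees fall by only $O(k^{1/2})$ and remain above $k+2d$. Let $G_2$ be the resulting $k$-connected graph, and let $F$ be its forest of critical edges.

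For each $i$, start from $G_2$ and repeat the following $d$ times: take $k$ disjoint $A_i$–$B_i$ paths and clean their edges. Discard the paths that contain new critical edges. This gives $d$ systems of at least $k-\omega$ paths, and no edge outside $F$ lies in two of them.

Form $J$ from $G_2$ by adding new vertices $s_j,t_j,v_j$ for $1\le j\le k$. Join each $s_j$ to all of $V(G_2)$, and join each $v_i$ to $B_i$ and to every $t_j$. The terminal pairs are $\{s_j,t_j\}$.

Choose $i$ uniformly, and choose one of its systems uniformly. Prefix the paths of that system by distinct, uniformly chosen vertices $s_j$, and add all the one-vertex paths $t_j$. This is a random fan at $v_i$ that serves at least $k-\omega$ pairs. The forest $F$ is thin, each edge outside $F$ has conditional probability at most $1/d$, and no fan uses any $v_j$. So Lemma 4 applies.

By the last assertion of that lemma, each of the resulting $k-o(k)$ disjoint paths has the form $s_jPv_it_j$, where $P$ is a path in $G_2$ that starts in $A_i$ and ends in $B_i$. The indices $i$ are distinct. We route the remaining edges of $H$ through $R$, which proves the upper bound.

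For the lower bound, let $H$ be simple, and delete the edges of a copy of $H$ from $K_{h+k-1}$. A subdivision on that copy's vertices would need $k$ further vertices, but only $k-1$ exist. The two sides of any vertex cut span a complete bipartite subgraph of $H$, so each has at most $\Delta(H)$ vertices. The connectivity is therefore at least $h+k-1-2\Delta(H)$. ∎
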